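# The Tate conjecture and reduction modulo primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that, for one prime $\ell_0$, all $\ell_0$-adic Tate classes in characteristic $0$ are algebraic. Let $X$ be any smooth projective variety in characteristic $0$. We show that, after a finite extension of the ground field, the strong Tate conjecture and the standard conjectures hold for all powers of a density one set of reductions of $X$. Over a number field we also show that $H^*(X,\mathbb F_\ell)$ is a semisimple Galois module for all but finitely many $\ell$.

*Mathematics subject classification:* 14C25, 14F20, 14G15, 11F80

&nbsp;

For a finitely generated field $k$, write $\Gamma_k$ for its absolute Galois group. If $Y/k$ is smooth and projective and $\ell\neq\operatorname{char}(k)$, put $H_\ell(Y)=\bigoplus_i H^i(Y_{\bar k},\mathbb Q_\ell)$. The Tate classes are the elements of the spaces $H^{2n}_\ell(Y)(n)$ with finite $\Gamma_k$-orbit. The strong Tate conjecture for $Y$ consists of two statements:

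- $(\mathrm S_\ell)$ The action of $\Gamma_k$ on $H_\ell(Y)$ is semisimple.
- $(\mathrm T_\ell)$ The Tate classes are spanned over $\mathbb Q_\ell$ by classes of algebraic cycles on $Y_{\bar k}$.

We work under the following hypothesis.

- $(\mathrm T)$ There is a prime $\ell_0$ such that $(\mathrm T_{\ell_0})$ holds for all smooth projective varieties over finitely generated fields of characteristic $0$.

Moonen [11] proved that $(\mathrm T)$ implies $(\mathrm S_{\ell_0})$ for all these varieties; see also André [1]. His result in characteristic $p$ assumes both the Tate conjecture and the equality of numerical and homological equivalence over finite fields. We have not been able to remove the second assumption for arbitrary varieties in characteristic $p$, and that question remains open. We prove instead that, for most reductions of any given variety, both assumptions and the conclusion already follow from the conjecture in characteristic $0$.

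Throughout, $X$ is a smooth projective geometrically connected variety of dimension $d\ge1$ over a finitely generated field $K$ of characteristic $0$.

*Theorem 1. — Assume $(\mathrm T)$. There are a finite extension $L/K$, an integral scheme $S$, smooth of finite type over $\mathbb Z$ with function field $L$, a smooth projective model $\mathcal X\to S$ of $X_L$, and a set $\Sigma$ of closed points of $S$ of Dirichlet density $1$, with the following property. Let $s\in\Sigma$ have residue characteristic $p$, and let $Y=X_s^m$ be any power of the fibre at $s$. Then:*

*(a) $(\mathrm S_\ell)$ and $(\mathrm T_\ell)$ hold for $Y$, for every $\ell\ne p$.*

*(b) For cycles with rational coefficients on $Y_{\overline{k(s)}}$, numerical equivalence coincides with $\ell$-adic homological equivalence, for every $\ell\neq p$.*

*(c) The standard conjectures of Lefschetz type and of Hodge type hold for $Y_{\overline{k(s)}}$, for every polarization obtained by specializing a polarization of $X^m$.*

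The idea is to obtain every Tate class on $Y$ by evaluating, at Frobenius, a polynomial map whose coefficients are algebraic cycles in characteristic $0$. From now on we assume $(\mathrm T)$, and cycles have rational coefficients.

&nbsp;

*The group $G$.* Embed $\bar K$ in $\mathbb C$ and let $H=H^*(X(\mathbb C),\mathbb Q)$, so that $H\otimes\mathbb Q_\ell=H_\ell(X)$. By a *tensor space* we mean a space $H^{\otimes m}(n)=H^*(X^m)(n)$. The group $\prod_i\mathrm{GL}(H^i)\times\mathbb G_m$ acts on these spaces, with $t\in\mathbb G_m$ acting on $\mathbb Q(n)$ by $t^{-n}$. Let $G$ be the $\mathbb Q$-subgroup that fixes the classes of all cycles on all $X_{\bar K}^m$, and let $\nu\colon G\to\mathbb G_m$ be the last projection.

As $G$ fixes an ample class, $\nu$ is determined by the action on $H^2$, so $G$ embeds in $\mathrm{GL}(H)$. As $G$ fixes the diagonal, Poincaré duality $H^\vee\cong H(d)$ is $G$-equivariant.

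Let $G'$ be the identity component of the Zariski closure of the image of $\Gamma_K$ acting on $H_{\ell_0}(X)\oplus\mathbb Q_{\ell_0}(1)$. By [11], Theorem 1, it is reductive. It is therefore the stabilizer of its invariant tensors ([6], Proposition 3.1). These tensors are the Tate classes, which by $(\mathrm T)$ are spanned by algebraic classes. Hence $G'=G\otimes\mathbb Q_{\ell_0}$.

It follows that $G$ is connected and reductive, and that its invariants in any tensor space are exactly the algebraic classes. In particular, every $G$-equivariant linear map between tensor spaces is induced by an algebraic correspondence.

Choose $L$ such that $\Gamma_L$ maps into $G'$. Averaging over Galois conjugates shows that every algebraic class is then represented by a cycle defined over $L$. So for every $\ell$ the Galois action is a homomorphism
$$\rho_\ell\colon\Gamma_L\to G(\mathbb Q_\ell),$$
and the image under $\rho_{\ell_0}$ of any open subgroup is Zariski dense.

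Choose any model $\mathcal X\to S$ as in the theorem. Let $s$ be a closed point, whose residue field has $q$ elements and characteristic $p$. For $\ell\ne p$, identify $H_\ell(X_s)$ with $H_\ell(X)$ by smooth proper base change. The geometric Frobenius becomes an element $F_{s,\ell}\in G(\mathbb Q_\ell)$ with $\nu(F_{s,\ell})=q$. A cycle on $X_L^m$ specializes to $X_s^m$: take its closure in $\mathcal X^m$ and pull back to the fibre. This preserves its $\ell$-adic class for every $\ell\ne p$.

&nbsp;

*Covariants give cycles.* Let $W=H^{\otimes m}(n)$. A *covariant* is a morphism of $\mathbb Q$-varieties $f\colon G\to W$ such that $f(hgh^{-1})=h\cdot f(g)$.

*Lemma 1. — For every covariant $f$ and every closed point $s$, there is a cycle $Z_f$ of codimension $n$ on $X_s^m$ whose $\ell$-adic class is $f(F_{s,\ell})$ for all $\ell\neq p$.*

*Proof.* The map $g\mapsto(g,g^{-1})$ is an equivariant closed embedding of $G$ in $E=\operatorname{End}(H)\oplus\operatorname{End}(H)$. Since $G$ is reductive, the restriction map
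$$(\mathbb Q[E]\otimes W)^G\to(\mathbb Q[G]\otimes W)^G$$
is surjective. Decomposing a lift of $f$ into bihomogeneous parts, we may assume that
$$f(g)=u\bigl(g^{\otimes a}\otimes(g^{-1})^{\otimes b}\bigr),$$
where $u\colon\operatorname{End}(H)^{\otimes(a+b)}\to W$ is linear and $G$-equivariant.

Now $\operatorname{End}(H)=H^{\otimes2}(d)$, so $u$ is induced by a cycle of codimension $n+(a+b)d$ on $X_L^{2(a+b)}\times X_L^m$. On $X_s^2$, both $F_{s,\ell}$ and $F_{s,\ell}^{-1}$ are classes of cycles independent of $\ell$: the graph of Frobenius, suitably oriented, and $q^{-d}$ times its transpose. Apply the specialization of $u$ to the exterior product of $a$ copies of the first cycle and $b$ copies of the second. ∎

Taking $W=\mathbb Q$, we see that the image of $F_{s,\ell}$ in $\operatorname{Spec}\mathbb Q[G]^G$ is a rational point $c_s$ independent of $\ell$.

&nbsp;

*The set $\Sigma$.* Over an algebraically closed field, semisimple conjugacy classes of $G$ are closed. Two elements have the same image in $\operatorname{Spec}\mathbb Q[G]^G$ if and only if their semisimple parts are conjugate. See [17], §6.

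Call $g$ *generic* if the Zariski closure of $g^{\mathbb Z}$ is a maximal torus. This torus is then the centralizer of $g$. So an element whose semisimple part is generic has trivial unipotent part.

Let $\Sigma$ be the set of $s$ such that $c_s$ is the image of a generic element of $G(\overline{\mathbb Q})$. For $s\in\Sigma$, and over any algebraically closed field of characteristic $0$, the elements lying over $c_s$ form a single conjugacy class, and they are generic. In particular $F_{s,\ell}$ is generic for every $\ell\neq p$.

The next lemma is Serre's theorem on Frobenius tori [15]. We recall the argument.

*Lemma 2. — The set $\Sigma$ has density $1$.*

*Proof.* The points with prime residue field have density $1$, so suppose $q=p$. Fix a maximal torus $T\subset G_{\overline{\mathbb Q}}$ and a basis of $H_{\overline{\mathbb Q}}$ consisting of weight vectors, of cohomological degrees $i_1,\dots,i_b$. Thus $T\subset\mathbb G_m^b$. Let $t=(\alpha_1,\dots,\alpha_b)\in T(\overline{\mathbb Q})$ lie over $c_s$.

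By [5], the $\alpha_j$ are the roots of a monic integral polynomial of degree $b$, and all complex absolute values of $\alpha_j$ equal $p^{i_j/2}$. By duality, $p^d/\alpha_j$ is also an algebraic integer. Kronecker's theorem now shows that, for $e\in\mathbb Z^b$, the number $t^e$ is a root of unity if and only if
$$\sum_j e_ji_j=0\qquad\text{and}\qquad\sum_j e_j\operatorname{val}(\alpha_j)=0$$
for all valuations of $\overline{\mathbb Q}$ with $\operatorname{val}(p)=1$.

The numbers $\operatorname{val}(\alpha_j)$ lie in $[0,d]$ and have denominator at most $b$. So the lattice $R$ of such $e$ belongs to a finite set independent of $s$. The roots of unity in question lie in a field of degree at most $b!$, so they are killed by a fixed integer $N$.

If $t$ is not generic, then $R$ contains a character that is nontrivial on $T$. Choose one such character $e_R$ for each lattice $R$ that occurs in this way. The product of all Weyl conjugates of the functions $t^{Ne_R}-1$ defines a nonzero function $\varphi\in\overline{\mathbb Q}[G]^G$. It vanishes at $c_s$ whenever $q=p$ and $s\notin\Sigma$.

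Every nonempty open subset of the $\ell_0$-adic Lie group $\rho_{\ell_0}(\Gamma_L)$ is Zariski dense in $G$. Hence the zero set of $\varphi$ in this group is closed of Haar measure $0$. The Chebotarev density theorem for $S$ finishes the proof. ∎

&nbsp;

*Proof of (a) and (b).* Let $s\in\Sigma$ and $\ell\neq p$. Put $F=F_{s,\ell}$, and let $T_F\subset G\otimes\mathbb Q_\ell$ be the maximal torus generated by $F$. As $F$ is semisimple, $(\mathrm S_\ell)$ holds for $Y=X_s^m$. As $T_F$ is connected, the Tate classes in $W\otimes\mathbb Q_\ell$, for $W=H^{\otimes m}(n)$, are precisely the $T_F$-invariants.

Let $\xi$ be such an invariant. The conjugacy class of $F$ is a closed subvariety of $G\otimes\mathbb Q_\ell$ isomorphic to $G/T_F$, and $hFh^{-1}\mapsto h\xi$ is an equivariant map on it. By reductivity, this map extends to an element of
$$(\mathbb Q_\ell[G]\otimes W)^G=(\mathbb Q[G]\otimes W)^G\otimes\mathbb Q_\ell .$$
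Evaluating at $F$ and using Lemma 1, we find that $\xi$ is a $\mathbb Q_\ell$-linear combination of classes of cycles $Z_f$. This proves (a).

The Poincaré pairing remains perfect on $T_F$-invariants, and these are spanned by algebraic classes. So a numerically trivial cycle has zero class, which proves (b).

We note a consequence. Let $A^n$ be the space of codimension $n$ cycles on $Y_{\overline{k(s)}}$ modulo numerical equivalence. The intersection pairing is nondegenerate, so $A^n\otimes\mathbb Q_\ell$ injects into cohomology. The classes $Z_f$ form a $\mathbb Q$-subspace of $A^n$ that spans $A^n\otimes\mathbb Q_\ell$. Hence *every element of $A^n$ is of the form $Z_f$.*

&nbsp;

*Proof of (c).* Let $\eta$ be a polarization of $X^m$, and put $D=md$. The inverses of the hard Lefschetz isomorphisms for $\eta$ are $G$-equivariant. They are therefore algebraic, and so are their specializations. This is the conjecture of Lefschetz type.

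For the conjecture of Hodge type we must show that
$$(-1)^n\deg\bigl(Z^2\cdot\eta^{D-2n}\bigr)>0\tag{1}$$
for every nonzero primitive $Z\in A^n$ with $2n\le D$. We do this by moving Frobenius into a real form of $G$.

Algebraic classes are Hodge classes, so the Weil operator $C$ lies in $G(\mathbb R)$, with $\nu(C)=1$. Let $w\colon\mathbb G_m\to G$ be the central cocharacter acting on $H^i$ by $t^i$. Then $C^2=w(-1)$ and $\nu(w(t))=t^2$. Put $G^1=\ker\nu$, and define an involution of $G(\mathbb C)$ by $\sigma(g)=C\bar gC^{-1}$.

The Lefschetz decomposition and the Hodge–Riemann relations give a $G^1$-invariant bilinear form $Q$ on $H$ such that $Q(x,C\bar y)$ is a positive definite hermitian form. The adjoint of $g\in G^1(\mathbb C)$ for this form is $\sigma(g)^{-1}$. Thus $G^1(\mathbb C)$ is self-adjoint, and $U=G^1(\mathbb C)^\sigma$ is a maximal compact subgroup [12]. Every compact subgroup of $G^1(\mathbb C)$ is conjugate to a subgroup of $U$.

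Take $t\in G(\mathbb C)$ over $c_s$. It is semisimple, and by [5] the element $t\cdot w(q^{-1/2})\in G^1(\mathbb C)$ has all its eigenvalues of absolute value $1$. This element is therefore conjugate to some $u\in U$. Then $\gamma=w(q^{1/2})u$ lies over $c_s$ and satisfies $\sigma(\gamma)=\gamma$.

Write $Z=Z_f$ and put $x=f(\gamma)$. As $w$ centralizes $\gamma$, it fixes $x$, so $x\in H^{2n}(X^m,\mathbb C)(n)$. The fibre over $c_s$ is a single conjugacy class defined over $\mathbb Q$. Hence a covariant vanishes at $F_{s,\ell}$ if and only if it vanishes at $\gamma$. Applying this to $f$ and to $\eta^{D-2n+1}f$, we see that $x$ is nonzero and primitive.

Since $f$ is equivariant and defined over $\mathbb Q$,
$$C\bar x=C\cdot f(\bar\gamma)=f(C\bar\gamma C^{-1})=x .$$
Finally, $g\mapsto\int f(g)^2\,\eta^{D-2n}$ belongs to $\mathbb Q[G]^G$, so it takes the same value at $F_{s,\ell}$ and at $\gamma$. The left side of (1) is therefore
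$$(-1)^n\int_{X^m(\mathbb C)}x\cdot C\bar x\cdot\eta^{D-2n},$$
which is positive by the Hodge–Riemann relations. ∎

&nbsp;

*Remarks.* — (i) The proof uses only $(\mathrm S_{\ell_0})$ for $X$ and $(\mathrm T_{\ell_0})$ for the powers of $X$. The conclusion is unconditional whenever these are known.

(ii) The cycles $Z_f$ need not lift to characteristic $0$. The classes that come from $X^m$ have rank $\dim W^G$, whereas $A^n$ has rank $\dim W^T$ for a maximal torus $T$. For example, let $X$ be a surface whose transcendental part of $H^2(1)$ has odd dimension, with $G$ acting on it through the full special orthogonal group. Then the theorem produces one new divisor class on $X_s$ for each $s\in\Sigma$.

(iii) The method needs the extension $L/K$. Take the product of two elliptic curves over $\mathbb Q$ with complex multiplication by different fields. At a positive proportion of primes both curves are supersingular, and the isogenies between their reductions are not values of covariants.

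(iv) The closest earlier results that we know concern special varieties. For abelian varieties over finite fields, Milne [9], [10] deduced the Tate conjecture and the Hodge standard conjecture from the Hodge conjecture for CM abelian varieties, with no restriction on the prime. A proof of that Hodge conjecture is given in the recent preprint [13]. The idea of parametrizing Tate classes by equivariant vector-valued functions on a reductive group, evaluated at a generic Frobenius element, appears in the work of Xiao and Zhu [18] on Shimura varieties. Theorem 1 is conditional and omits a set of points of density $0$, but it applies to every variety.

&nbsp;

We now reduce the coefficients instead of the variety. In positive characteristic, Cadoret, Hui and Tamagawa ([3], Corollary 11.1) deduced the $\mathbb F_\ell$-version of the strong Tate conjecture from the $\mathbb Q_\ell$-version. Over number fields we obtain the semisimplicity half of such a statement.

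*Theorem 2. — Assume $(\mathrm T)$, and let $K$ be a number field. Then $H^*(X_{\bar K},\mathbb F_\ell)$ is a semisimple $\Gamma_K$-module for all but finitely many primes $\ell$.*

The argument follows Serre's treatment of Borel subgroups in [14]. Hui's results [8] on the semisimplified representations are closely related.

*Proof.* Enlarge $L$ so that, at each finite place, inertia acts unipotently on $H_\ell(X)$ for all $\ell$ other than the residue characteristic. This is possible by [2], Proposition 6.3.2.

For large $\ell$ the cohomology of $X$ has no $\ell$-torsion, and $G$ has a reductive model over $\mathbb Z_\ell$ acting on it. We thus obtain $\bar\rho_\ell\colon\Gamma_L\to G(\mathbb F_\ell)$. For each $\ell$ choose a prime $\mathfrak l$ of $\overline{\mathbb Q}$ above $\ell$. Fix a maximal torus $T$ and a Borel subgroup containing it in $G_{\overline{\mathbb Q}}$. They have good reduction at $\mathfrak l$ for large $\ell$.

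We claim that for large $\ell$ the image of $\bar\rho_\ell$ lies in no proper parabolic subgroup of $G_{\overline{\mathbb F}_\ell}$. This implies the theorem. Indeed, the image is then $G$-completely reducible. By [16], Théorème 5.4, it acts semisimply on any representation of $G$ whose weights $\mu$ satisfy $\sum_{\alpha>0}\langle\mu,\alpha^\vee\rangle<\ell$. This applies to $H^*(X_{\bar K},\mathbb F_\ell)$ for large $\ell$. Semisimplicity passes from $\Gamma_L$ to $\Gamma_K$ when $\ell\nmid[L:K]$.

Suppose the claim is false. Then, for infinitely many $\ell$, the image lies in a proper parabolic subgroup $P_\ell$ of one fixed type. Let $r$ be the dimension of its unipotent radical, and let $\lambda\neq0$ be the sum of the roots in the unipotent radical of the standard parabolic of this type. The determinant of the action on the Lie algebra of the unipotent radical of $P_\ell$ is a character
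$$\varepsilon_\ell\colon\Gamma_L\to\overline{\mathbb F}_\ell^\times .$$

Let $R(x,g)$ be the polynomial in $x$, with coefficients in $\overline{\mathbb Q}[G]^G$, such that
$$R(x,t)=\prod_{\lambda'}\bigl(x-\lambda'(t)\bigr)\qquad(t\in T),$$
where $\lambda'$ runs over the Weyl orbit of $\lambda$. For large $\ell$ and all $\gamma\in\Gamma_L$ we have
$$R\bigl(\varepsilon_\ell(\gamma),\bar\rho_\ell(\gamma)\bigr)=0\quad\text{in }\overline{\mathbb F}_\ell .\tag{2}$$

The character $\varepsilon_\ell$ is a subquotient of $\operatorname{End}(H^*(X_{\bar K},\overline{\mathbb F}_\ell))^{\otimes r}=H^*(X^{2r}_{\bar K},\overline{\mathbb F}_\ell)(rd)$. By our choice of $L$, it is unramified at the finite places not dividing $\ell$.

Take $\ell$ large, so that it is unramified in $L$ and $X$ has good reduction above it. The tame inertia weights of mod $\ell$ cohomology in degree $i$ are then bounded in absolute value by $i$ ([7]; see also [4]). So, through class field theory, $\varepsilon_\ell$ is given on $(\mathcal O_L\otimes\mathbb Z_\ell)^\times$ by a product of powers of the embeddings $\tau\colon L\to\overline{\mathbb Q}$, reduced modulo $\mathfrak l$, with exponents bounded independently of $\ell$. Passing to an infinite subset of primes, we may assume that the exponents are constant.

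The reciprocity law now provides a fixed character $\theta(a)=\prod_\tau\tau(a)^{n_\tau}$ of $L^\times$ with the following two properties, for all $\ell$ in our infinite set:

- $\theta(u)\equiv1\pmod{\mathfrak l}$ for every totally positive unit $u$;
- $\varepsilon_\ell(\mathrm{Frob}_v)\equiv\theta(\pi)\pmod{\mathfrak l}$ for every prime $v=(\pi)$ not dividing $\ell$, with $\pi$ totally positive.

An algebraic number that vanishes modulo infinitely many $\mathfrak l$ is zero. Hence $\theta$ is trivial on totally positive units. Since $c_v$ is independent of $\ell$, equation (2) likewise gives
$$R\bigl(\theta(\pi),c_v\bigr)=0\tag{3}$$
for every closed point $v=(\pi)$ of $S$ with $\pi$ totally positive.

Let $L'$ be the narrow Hilbert class field of $L$. As $\theta$ kills the totally positive units, class field theory gives a continuous character $\psi\colon\Gamma_{L'}\to\overline{\mathbb Q}_{\ell_0}^\times$ with $\psi(\mathrm{Frob}_v)=\theta(\pi)$ for almost all such $v$. By (3) and the Chebotarev theorem,
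$$R\bigl(\psi(\gamma),\rho_{\ell_0}(\gamma)\bigr)=0\qquad\text{for all }\gamma\in\Gamma_{L'}.$$

On the commutator subgroup of $\Gamma_{L'}$ we have $\psi=1$, and the image of this subgroup under $\rho_{\ell_0}$ is Zariski dense in $G^{\mathrm{der}}$. So $R(1,\cdot)$ vanishes on $G^{\mathrm{der}}$. Some Weyl conjugate of $\lambda$ is then trivial on the torus $T\cap G^{\mathrm{der}}$. This is impossible, as $\lambda$ is a nonzero element of the root lattice. ∎

The theorem does not assert that the Galois invariants in mod $\ell$ cohomology are algebraic. The proof excludes parabolic subgroups, but not subgroups such as $\mathrm{SO}_{2n}\subset\mathrm{SO}_{2n+1}$.

&nbsp;
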